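\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\bbC{\mathbb C}
\newcommand\bbR{\mathbb R}
\newcommand\bbQ{\mathbb Q}
\newcommand\bbZ{\mathbb Z}
\newcommand\CP{\mathbb{CP}}
\newcommand\cS{\mathcal S}
\newcommand\cR{\mathcal R}
\newcommand\cG{\mathcal G}
\newcommand\spnc{\operatorname{Spin}_{\bbC}}
\DeclareMathOperator{\cdeg}{c-deg}
\DeclareMathOperator{\Rind}{R-Ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\range}{range}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{cited}{Theorem}
\renewcommand\thecited{\Alph{cited}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Contact transformations of non-zero index}
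\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A contact transformation $\phi$ of a closed contact manifold is quantized by
the Fredholm operator $\cS\phi^*\cS$, where $\cS$ is a generalized Szeg\H o
projector. The index of this operator, the contact degree of $\phi$, vanishes
in dimensions one and three, and it has been asked whether it always vanishes.
In this paper we show that it does not. In every odd dimension at least five
there is a simply connected contact manifold with a transformation of degree
one, which therefore has no unitary quantization. The contact structures in
these examples are overtwisted. We prove that a simply connected, overtwisted
manifold of dimension $4k+1\geq5$ has a transformation of non-zero degree if
and only if its first Chern class is not torsion. In all dimensions we give the
corresponding criterion for transformations homotopic to the identity. We then
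pass to classical Szeg\H o projectors. In every complex dimension at least
three we find two Stein structures on one manifold, homotopic as almost complex
structures, whose boundaries are related by a contact transformation of
non-zero index. This cannot happen in complex dimension two. The indices are
computed with Epstein's gluing formula for subelliptic $\spnc$-Dirac operators.
\end{abstract}

\section*{Introduction}

Let $(Y,H)$ be a closed, connected, co-oriented contact manifold of dimension
$2n-1$. Boutet de Monvel and Guillemin attached to it a class of projections on
$L^2(Y)$, the generalized Szeg\H o projectors, modeled on the projection onto
boundary values of holomorphic functions, see~\cite{BG}. If $\cS_0,\cS_1$ are
two of them, then $\cS_1:\range\cS_0\to\range\cS_1$ is Fredholm, and its index
is written $\Rind(\cS_0,\cS_1)$. For a contact transformation $\phi$, always
assumed to preserve the co-orientation, put
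$\phi_*\cS=[\phi^{-1}]^*\cS\phi^*$. The \emph{contact degree} is
\begin{equation}
\cdeg(\phi)=\Rind(\cS,\phi_*\cS)
=\Ind\big(\cS\phi^*:\range\cS\to\range\cS\big).
\end{equation}
It is independent of $\cS$, and defines a homomorphism from the contact mapping
class group to $\bbZ$, see~\cite{EM}. We answer the following question in the
affirmative:
\begin{center}
\emph{Is there a contact transformation whose degree is not zero?}
\end{center}

The argument rests on three observations.
\begin{enumerate}
\item Epstein's formula~\cite{Ep} computes a relative index by gluing two
fillings. These need only be $\spnc$-manifolds. If both are copies of the same
manifold, then the analytic terms in the formula cancel.
\item What remains makes sense for any diffeomorphism that preserves $H$ up to
homotopy of almost contact structures. If $H$ is overtwisted, such a
diffeomorphism is isotopic to a contact transformation.
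\item Attaching the same handles to both fillings does not change the bordism
class of the glued space. An index found on an overtwisted manifold can thus be
carried, by Legendrian surgery, to the boundary of a Stein domain.
\end{enumerate}
An overtwisted manifold has no strictly pseudoconvex complex filling, so the
generality in the first item is what we need. In our basic example the filling
is $S^2\times D^4$, and the glued space is $\CP^3$.

The question has its origin in Weinstein's work on elliptic Fourier integral
operators. A contact transformation between co-sphere bundles can be quantized
by a unitary operator exactly when its index vanishes. In~\cite{We} Weinstein
placed this index in the setting of Stein domains, and remarked on the scarcity
of examples for which it might be non-zero. Zelditch studied the operators
$\cS\phi^*\cS$ on general contact manifolds, and raised the possibility that
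their index is always zero, see the end of Section~5 in~\cite{Ze}. The
existence of invertible quantizations also enters the work of Mathai and
Melrose on bundles of pseudodifferential algebras~\cite{MM}.

Formul{\ae} for the index were then found. Epstein and Melrose identified the
contact degree with the index of a Dirac operator on the mapping torus, and
showed that it vanishes in dimension three~\cite{EM}. Leichtnam, Nest and
Tsygan treated pairs of co-sphere bundles~\cite{LNT}, and Epstein proved the
general gluing formula~\cite{Ep}. The question is posed again in the recent
paper~\cite{Fam}, where it is attributed to Schrohe, together with the broader
problem of deciding when the degree vanishes. It is noted there that the degree
vanishes on $S^*M$ if $\dim M$ is odd or equal to four. We know of no earlier
example of non-zero degree.

Several of our tools come from contact and differential topology. The second
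observation is the classification theorem of Borman, Eliashberg and
Murphy~\cite{BEM}. The use of surgery theory to produce bundles with
prescribed characteristic numbers follows Hanke, Schick and Steimle~\cite{HSS}
and Krannich, Kupers and Randal-Williams~\cite{KKR}. The idea of obtaining
several Stein fillings by simultaneous surgeries on an overtwisted manifold is
Lazarev's~\cite{La}.

We should state the limits of the results. All of our self-maps of non-zero
degree act on overtwisted manifolds. We do not decide whether a fillable
contact manifold can have one. In particular we do not decide Weinstein's
original question, which concerns the standard structure on a co-sphere bundle.
Theorem~\ref{thm:coball} does show that, in even dimensions at least eight,
vanishing in that case cannot follow from the almost contact structure alone.

\section{Outline of Results}

The first result answers the question in each dimension where it was open.

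\begin{theorem}\label{thm:one}
For every $n\geq3$ the manifold $S^2\times S^3\times\CP^{n-3}$ carries a
contact structure with a contact transformation $\phi$ such that
$\cdeg(\phi)=1$.
\end{theorem}

The powers of $\phi$ realize every integer. As the manifold is simply
connected, the index cannot be removed by changing the symbol.

\begin{corollary}\label{cor:unitary}
Let $\phi$ be as in Theorem~\ref{thm:one}. No operator on $\range\cS$ of the
form $\cS a\phi^*+K$, with $a$ a nowhere vanishing continuous function and $K$
compact, is invertible.
\end{corollary}

Next we ask which contact manifolds admit such transformations. For simply
connected, overtwisted manifolds of dimension $4k+1$ the answer is complete.

\begin{theorem}\label{thm:odd}
Let $(Y,H)$ be closed and simply connected, of dimension $4k+1\geq5$. If
$c_1(H)$ is torsion, then every contact transformation has degree zero. If
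$c_1(H)$ is not torsion and $H$ is overtwisted, then there is a contact
transformation of non-zero degree.
\end{theorem}

This is deduced from a criterion that holds in every dimension. For a complex
vector bundle $E$ let $P_j(E)=j!\ch_j(E)$, the $j$th power sum of the Chern
roots. The Todd class $\Td$, the Hirzebruch class $L$ and the total Chern class
$c$ each have the form
\begin{equation}
F(E)=\exp\Big(\sum_{j\geq1}f_jP_j(E)\Big),\qquad f_j\in\bbQ .
\end{equation}
Write $F_i$ for the component of degree $2i$. If $\dim Y=2n-1$, we set
\begin{equation}\label{eq:prime}
F'(H)=\sum_{j=1}^nf_jF_{n-j}(H)\in H^{\mathrm{even}}(Y;\bbQ).
\end{equation}

\begin{theorem}\label{thm:crit}
Let $(Y,H)$ be closed and simply connected, of dimension $2n-1\geq5$. Consider
the condition
\begin{equation}\label{eq:crit}
\Td'(H)\notin\bbQ\,L'(H)+\bbQ\,c'(H).
\end{equation}
If some contact transformation homotopic to the identity has non-zero degree,
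then~\eqref{eq:crit} holds. If $H$ is overtwisted, then the converse is true.
\end{theorem}

We turn to Weinstein's setting of two Stein domains and their classical Szeg\H
o projectors. In complex dimension two the relative index is a quarter of the
difference of the values of $\chi+\operatorname{sig}$ on the two domains, see
Section~12 of~\cite{Ep}. It therefore vanishes if they are orientedly
diffeomorphic. Nothing of the kind is true in higher dimensions.

\begin{theorem}\label{thm:stein}
For every $n\geq3$ there is a compact $2n$-manifold $X$ with Stein domain
structures $J_0,J_1$, homotopic as almost complex structures, and a contact
transformation $\phi:b(X,J_1)\to b(X,J_0)$, such that the classical Szeg\H o
projectors satisfy
\begin{equation}
\Rind(\cS_0,\phi_*\cS_1)\neq0 .
\end{equation}
For $n\geq4$ one can take $X=\CP^2\times D^{2n-4}$. For $n=3$ one can take
$X=S^2\times D^4$, and every integer occurs as the index.
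\end{theorem}

\begin{theorem}\label{thm:coball}
For every even $n\geq8$ there is a closed, simply connected $n$-manifold $M$
with the following properties.
\begin{enumerate}
\item The standard contact structure on $S^*M$ is homotopic, through almost
contact structures, to a contact structure having a transformation of non-zero
degree.
\item The conclusion of Theorem~\ref{thm:stein} holds for the co-ball bundle
$X=B^*M$, with $J_0$ and $J_1$ homotopic to its standard almost complex
structure.
\end{enumerate}
\end{theorem}

In Section~\ref{s:glue} we use the gluing formula to extend the degree to a
group of diffeomorphisms. Theorem~\ref{thm:one} is proved in
Section~\ref{s:one} and Theorem~\ref{thm:crit} in Section~\ref{s:crit}.
Section~\ref{s:stein} contains the construction of Stein structures. The
remaining theorems follow from the computations in Section~\ref{s:cases}. A
lemma on stable complex structures is proved in the appendix.

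\section{The gluing formula and the formal degree}\label{s:glue}

An almost contact structure on $Y$ is a co-oriented hyperplane field with a
complex structure. Up to homotopy, this is the same as an orthogonal complex
structure on $TY\oplus\bbR$. It is then a section of a bundle with the simply
connected fiber
\begin{equation}
\Gamma_n=SO(2n)/U(n).
\end{equation}

A \emph{$\spnc$-filling} of a contact manifold $(Y,H)$ is a compact
$\spnc$-manifold $X$ with boundary $Y$, whose structure on a collar comes from
an almost complex structure that is compatible with $H$ and makes the boundary
strictly pseudoconvex. Any $\spnc$-manifold that bounds $Y$, with the
$\spnc$-structure determined by $H$, can be given such a collar. We use metrics
normalized as in~\cite{Ep}. A generalized Szeg\H o projector $\cS$ determines a
subelliptic boundary condition $\cR$ for the even Dirac operator $\eth_X$, and
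$(\eth_X,\cR)$ is Fredholm.

\begin{cited}[Epstein, {\cite[Section 10]{Ep}}]\label{thm:A}
Let $X_0,X_1$ be $\spnc$-fillings, let $\cS_j$ be a generalized Szeg\H o
projector on $bX_j$, and let $\phi:bX_1\to bX_0$ be a contact transformation.
The manifold $\widetilde X=X_0\cup_\phi\overline{X_1}$ has a $\spnc$-structure,
with first Chern class restricting to $c_1(X_j)$ on $X_j$, such that
\begin{equation}\label{eq:AW}
\Rind(\cS_0,\phi_*\cS_1)=\Ind(\eth_{\widetilde X})
-\Ind(\eth_{X_0},\cR_0)+\Ind(\eth_{X_1},\cR_1).
\end{equation}
The last two terms vanish if the $X_j$ are Stein domains and the $\cS_j$ are
their classical Szeg\H o projectors.
\end{cited}

\begin{cited}[Borman, Eliashberg, Murphy, \cite{BEM}]\label{thm:B}
Every almost contact structure on a closed, connected manifold is homotopic to
an overtwisted contact structure, which is unique up to isotopy.
\end{cited}

For a closed oriented manifold $Z$ and $c\in H^2(Z;\bbQ)$ we put
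\begin{equation}
I(Z,c)=\langle e^{c/2}\hat A(Z),[Z]\rangle .
\end{equation}
This is a bordism invariant of the pair $(Z,c)$. By the Atiyah-Singer theorem
it is the index of the Dirac operator of any $\spnc$-structure with first Chern
class $c$. For a stably complex manifold with $c=c_1$ it is the Todd genus.

For the rest of this section $(Y,H)$ is a closed, simply connected almost
contact manifold of dimension at least five. By a \emph{filling} we mean a
compact oriented manifold $A$, an identification $bA=Y$, and a class in
$H^2(A;\bbQ)$ that extends $c_1(H)$. Cobordisms are understood in the same
sense. Stably complex fillings always exist, because the complex bordism groups
vanish in odd degrees~\cite{Mi}. Since $H^1(Y;\bbQ)=0$, the classes on two
fillings $A,B$ glue to a unique class $c$ on $A\cup_Y\overline B$, and we set
\begin{equation}
\langle A,B\rangle=I(A\cup_Y\overline B,c).
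\end{equation}

Let $\cG(Y,H)$ be the group of diffeomorphisms $\psi$ of $Y$ for which
$\psi^*H$ is homotopic to $H$ as an almost contact structure. For
$\psi\in\cG(Y,H)$, let $A^\psi$ be the filling $A$ with its boundary
identification followed by $\psi$. Let $Z_\psi$ be the mapping torus. By the
Wang sequence, there is a unique class $c_\psi\in H^2(Z_\psi;\bbQ)$ that
restricts to $c_1(H)$ on the fiber.

\begin{lemma}\label{lem:rules}
Let $A,B,C$ be fillings of $Y$.
\begin{enumerate}
\item[(a)] $\langle A,A\rangle=0$ and
$\langle A,B\rangle+\langle B,C\rangle=\langle A,C\rangle$.
\item[(b)] Let $K$ be a cobordism from $Y$ to a simply connected $Y_1$, and let
$B_1$ be a filling of $Y_1$. Then
\[
\langle A\cup K,B_1\rangle=\langle A,B_1\cup\overline K\rangle
\quad\text{and}\quad
\langle A\cup K,B\cup K\rangle=\langle A,B\rangle .
\]
\item[(c)] For $\psi\in\cG(Y,H)$ we have
$\langle A,A^\psi\rangle=I(Z_\psi,c_\psi)$, with a suitable convention for
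orienting mapping tori.
\end{enumerate}
\end{lemma}

\begin{proof}
The double of $A$ bounds $A\times[0,1]$. Next take the product of
$(A\cup\overline B)\amalg(B\cup\overline C)$ with an interval. At one end,
identify the two copies of $B$, each shrunk away from its boundary by a collar.
The result is a bordism to $A\cup\overline C$. The cohomology class extends
over it, as the classes agree on the identified parts. This proves (a). The
same identification of the two copies of $A$ in $A\cup\overline{A^\psi}$ gives
a bordism to $Z_\psi$, which proves (c).

In the first identity of (b) the two closed manifolds are the same. Using it
twice, together with (a), we get
\[
\langle A\cup K,B\cup K\rangle
=\langle A,B\rangle+\langle B,B\cup K\cup\overline K\rangle
=\langle A,B\rangle+\langle B\cup K,B\cup K\rangle ,
\]
and the last term is zero.
\end{proof}

\begin{definition}
The \emph{formal degree} of $\psi\in\cG(Y,H)$ is
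$\delta(\psi)=I(Z_\psi,c_\psi)$.
\end{definition}

It depends only on the smooth isotopy class of $\psi$. By parts (a) and (c) of
the lemma, $\delta$ is a homomorphism.

\begin{proposition}\label{prp:formal}
Suppose that $H$ is a contact structure. Then $\cdeg(\phi)=\delta(\phi)$ for
every contact transformation $\phi$. If $H$ is overtwisted, then every
$\psi\in\cG(Y,H)$ is isotopic to a contact transformation, whose degree is
$\delta(\psi)$.
\end{proposition}

\begin{proof}
Choose a $\spnc$-filling $A$. Apply Theorem~\ref{thm:A} with $X_0=X_1=A$ and
$\cS_0=\cS_1$. The two boundary terms cancel, leaving
$\cdeg(\phi)=\langle A,A^\phi\rangle=\delta(\phi)$. (This is the formula
of~\cite{EM} in the simply connected case.)

If $H$ is overtwisted, then so is $\psi^*H$, and the two are homotopic. By
Theorem~\ref{thm:B} there is a diffeomorphism $h$, isotopic to the identity,
with $h^*\psi^*H=H$. The required transformation is $\psi\circ h$.
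\end{proof}

We also need to know how $\delta$ behaves under connected sums. After an
isotopy, an element of $\cG(Y,H)$ is the identity on a given ball.

\begin{lemma}\label{lem:sum}
Let $\psi_j\in\cG(Y_j,H_j)$, $j=1,2$, be the identity near the balls used to
form $Y_1\#Y_2$. Then $\psi_1\#\psi_2$ belongs to $\cG(Y_1\#Y_2,H_1\#H_2)$, and
\[
\delta(\psi_1\#\psi_2)=\delta(\psi_1)+\delta(\psi_2).
\]
\end{lemma}

\begin{proof}
Over the ball, a homotopy from $\psi_j^*H_j$ to $H_j$ is a loop in a space
homotopy equivalent to $\Gamma_n$. As $\pi_1(\Gamma_n)=0$, the homotopy can be
chosen to be constant there. This gives the first claim.

Attaching $S^1\times[0,1]\times D^{2n-1}$ along the two copies of
$S^1\times D^{2n-1}$ gives a bordism from $Z_{\psi_1}\amalg Z_{\psi_2}$ to
$Z_{\psi_1\#\psi_2}$. The attaching region is homotopy equivalent to two
circles, so classes of degree two extend over the bordism. By uniqueness, the
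extension of $(c_{\psi_1},c_{\psi_2})$ restricts to $c_{\psi_1\#\psi_2}$.
\end{proof}

\section{A transformation of degree one}\label{s:one}

Regard $S^3$ as the unit quaternions and $S^2$ as the unit imaginary
quaternions. On $Y_0=S^2\times S^3$ define
\begin{equation}
g(u,q)=(quq^{-1},q).
\end{equation}
Let $x$ generate $H^2(S^2;\bbZ)$. We use the same letter for its pullbacks.

\begin{lemma}\label{lem:five}
There is an almost contact structure $H_0$ on $Y_0$ with $c_1(H_0)=4x$. It is
unique up to homotopy, once the orientation is fixed. Moreover
$g\in\cG(Y_0,H_0)$ and $\delta(g)=\pm1$.
\end{lemma}

\begin{proof}
The manifold $Y_0$ is parallelizable, so its almost contact structures are maps
into $\Gamma_3\cong\CP^3$. As $\dim Y_0=5$, their homotopy classes correspond
bijectively to $H^2(Y_0;\bbZ)$. The sequence
\[
0\longrightarrow\pi_2(\Gamma_3)\longrightarrow\pi_1(U(3))=\bbZ
\longrightarrow\pi_1(SO(6))=\bbZ/2\longrightarrow0
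\]
shows that $c_1$ is $\pm2$ times the corresponding class. Hence every even
class is the Chern class of exactly one homotopy class of almost contact
structures. The map $g$ preserves the orientation, and it fixes $x$ because it
is the identity on $S^2\times\{1\}$. Thus $g\in\cG(Y_0,H_0)$.

Take the filling $A=S^2\times D^4$, with the class $4x$. Then
$A\cup\overline{A^g}$ is the $S^2$-bundle over $S^4$ associated to the Hopf
bundle $S^7\to S^4$ by the action of $S^3$ on $S^2=S^3/U(1)$. Its total space
is $S^7/U(1)=\CP^3$, and its fibers are projective lines. We may take $x$ to be
the restriction of the hyperplane class $h$. The glued class is then
$4h=c_1(\CP^3)$. So, up to the sign given by the orientation, $\delta(g)$ is
the Todd genus of $\CP^3$, which is one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Give $Y=Y_0\times\CP^{n-3}$ the almost contact structure
$H_0\oplus T\CP^{n-3}$. Let $H$ be an overtwisted contact structure homotopic
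to it. The map $\psi=g\times\mathrm{id}$ lies in $\cG(Y,H)$. With the filling
$S^2\times D^4\times\CP^{n-3}$, the glued space is $\CP^3\times\CP^{n-3}$, and
the glued class is its first Chern class. Hence $\delta(\psi)=\pm1$. By
Proposition~\ref{prp:formal}, one of $\psi$, $\psi^{-1}$ is isotopic to a
contact transformation of degree one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unitary}]
Since $Y$ is simply connected, $a=e^b$ for a continuous function $b$. The
projector $\cS$ commutes with continuous functions modulo compact operators.
Therefore $\cS e^{sb}\phi^*+sK$, for $0\leq s\leq1$, is a norm continuous
family of Fredholm operators on $\range\cS$. All of them have index one.
\end{proof}

\section{Transformations homotopic to the identity}\label{s:crit}

The classes in~\eqref{eq:prime} arise from the following calculation. Let $t$
generate $H^1(S^1;\bbZ)$, and let $E$ be a stable complex bundle on
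$Y\times S^1$ that restricts to $H$ on $Y$. Write
\begin{equation}
P_j(E)=P_j(H)+\tau_jt,\qquad \tau_j\in H^{2j-1}(Y;\bbQ),\qquad
\tau=\sum_{j=1}^n\tau_j .
\end{equation}
Since $t^2=0$, we have $F(E)=F(H)\big(1+\sum_jf_j\tau_jt\big)$. Consequently
\begin{equation}\label{eq:lin}
\langle F(E),[Y\times S^1]\rangle=\langle F'(H)\,\tau,[Y]\rangle .
\end{equation}
We abbreviate the right hand side to $F'\cdot\tau$.

\begin{proposition}\label{prp:surgery}
Let $(Y,H)$ be a closed, simply connected almost contact manifold of dimension
$2n-1\geq5$ that satisfies~\eqref{eq:crit}. Then there is a
$\psi\in\cG(Y,H)$, homotopic to the identity, with $\delta(\psi)\neq0$.
\end{proposition}

\begin{proof}
By Poincar\'e duality and~\eqref{eq:crit}, there is a class
$\tau\in H^{\mathrm{odd}}(Y;\bbQ)$ such that
\begin{equation}\label{eq:tau}
L'\cdot\tau=0,\qquad c'\cdot\tau=0,\qquad \Td'\cdot\tau\neq0 .
\end{equation}
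We are free to replace $\tau$ by a positive integer multiple, and do so several
times.

\emph{Step 1.} Let $\Sigma=(Y\times[0,1])/(Y\times\{0,1\})$. The Chern
character is a rational isomorphism, so after taking a multiple there is an
$\eta\in\widetilde K(\Sigma)$ with $P_j(\eta)=\tau_jt$ for all $j$. Let $BG$
denote the classifying space for stable spherical fibrations. Its homotopy
groups are finite, and so $[\Sigma,BG]$ is a finite group. After taking a
further multiple, the real bundle underlying $\eta$ lifts to
$[\Sigma,G/O]$.

Such a lift, or its negative, depending on conventions, determines a normal map
of degree one
\begin{equation}
f:(V,bV)\longrightarrow(Y\times[0,1],Y\times\{0,1\})
\end{equation}
that is a diffeomorphism on the boundary. It comes with a stable isomorphism
$TV\cong f^*(TY\oplus\eta)$, which on the boundary is the differential of $f$.
For this, and for the facts used in Step 2, see~\cite[Chapter 10]{Wa}.

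Identify the two ends of $V$ by means of $f$. We obtain a closed manifold $Z$,
a map $Z\to Y\times S^1$ of degree one, and a stable complex structure on $Z$
pulled back from $H\oplus\eta$. On $Y\subset Z$ it is the structure defined by
$H$. By~\eqref{eq:lin},
\begin{equation}\label{eq:numbers}
\operatorname{sig}(Z)=L'\cdot\tau=0,\qquad c_n[Z]=c'\cdot\tau=0,\qquad
\Td[Z]=\Td'\cdot\tau\neq0 .
\end{equation}

\emph{Step 2.} The target of $f$ is simply connected, of dimension $2n\geq6$.
If $n$ is even, the surgery obstruction of $f$, relative to the boundary, is
$\operatorname{sig}(V)/8$. This equals $\operatorname{sig}(Z)/8=0$. If $n$ is
odd, the obstruction lies in $\bbZ/2$. It is additive under stacking of normal
maps, and so it vanishes after we double $\tau$, $\eta$ and the lift.

We can therefore do surgery on the interior of $V$ to make $f$ a homotopy
equivalence. The description of the stable tangent bundle,
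and~\eqref{eq:numbers}, remain valid. By the $h$-cobordism theorem
$V\cong Y\times[0,1]$. Hence $Z$ is the mapping torus of a diffeomorphism
$\psi$, and $f$ provides a homotopy from $\psi$ to the identity.

\emph{Step 3.} Since $c_n[Z]=0$, Lemma~\ref{lem:destab} in the appendix shows
that $\psi\in\cG(Y,H)$. The class $c_1(Z)$ restricts to $c_1(H)$, and so it
equals $c_\psi$. Thus $\delta(\psi)=\pm\Td[Z]\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
The converse follows from Propositions~\ref{prp:surgery}
and~\ref{prp:formal}.

For the first assertion, let $\phi$ be a contact transformation homotopic to
the identity. The contact planes of the fibers form a complex bundle $E$ of
rank $n-1$ on $Z_\phi$, and $TZ_\phi\cong E\oplus\bbC$. There is a homotopy
equivalence $Y\times S^1\to Z_\phi$ that is the identity on a fiber. Use it to
pull back $E$, and define $\tau$ as above. By~\eqref{eq:lin} and
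Proposition~\ref{prp:formal},
\[
c'\cdot\tau=\pm c_n(E)[Z_\phi]=0,\qquad
L'\cdot\tau=\operatorname{sig}(Y\times S^1)=0,\qquad
\Td'\cdot\tau=\pm\cdeg(\phi).
\]
If $\cdeg(\phi)\neq0$, these equations imply~\eqref{eq:crit}.
\end{proof}

\section{Classical Szeg\H o projectors}\label{s:stein}

We use three results from symplectic topology. In each of them $n\geq3$.
\begin{enumerate}
\item[(i)] A compact almost complex $2n$-manifold built from handles of index
at most $n$ has a Weinstein structure in the given homotopy class. Every
Weinstein domain is Weinstein homotopic to a Stein domain. See
\cite[Chapter 13]{CE}. By Gray's theorem, such a homotopy changes the contact
boundary only by an isotopy.
\item[(ii)] Every Legendrian sphere in a contact $(2n-1)$-manifold is formally
Legendrian isotopic to a loose one, see~\cite{Mu}.
\item[(iii)] Contact $(+1)$-surgery on a loose Legendrian sphere produces an
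overtwisted manifold, see~\cite[Theorem 1.1]{CMP}.
\end{enumerate}
Recall that $(+1)$-surgery is the inverse of Legendrian surgery: the resulting
manifold contains a dual Legendrian sphere, and attaching a Weinstein handle
along this sphere gives back the original manifold.

\begin{proposition}\label{prp:stein}
Let $X$ be a Weinstein domain of dimension $2n\geq6$ with simply connected
boundary $(Y,H)$, and let $\psi\in\cG(Y,H)$. There are Stein domain structures
$J_0,J_1$ on $X$, both in the homotopy class of almost complex structures given
by the Weinstein structure, and a contact transformation
$\phi:b(X,J_1)\to b(X,J_0)$, such that
\begin{equation}
\Rind(\cS_0,\phi_*\cS_1)=\delta(\psi).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: an overtwisted manifold.} Attach a trivial Weinstein handle of
index $n-1$ to the ball, and call the new boundary $R$. It is diffeomorphic to
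$S^{n-1}\times S^n$. Let $U$ be the belt sphere of a cancelling $n$-handle.
Then $U$ is a Legendrian sphere in the standard $S^{2n-1}$, and $(+1)$-surgery
on $U$ gives $R$.

By (ii), choose a loose sphere $U'$ formally isotopic to $U$. Let $Q$ be the
result of $(+1)$-surgery on $U'$. By (iii), $Q$ is overtwisted. The formal
isotopy identifies $Q$ with $R$ as almost contact manifolds. Legendrian surgery
on the dual sphere $\Lambda_0\subset Q$ gives the standard $S^{2n-1}$. In
particular $\Lambda_0$ generates $H_{n-1}(Q;\bbZ)$.

Let $X^+$ be $X$ with a trivial handle of index $n-1$ attached, so that
$bX^+=Y\#R$. Put
\begin{equation}
Y'=Y\#Q\#R,
\end{equation}
with the sums taken away from $\Lambda_0$ and from an overtwisted disk. Then
$Y'$ is simply connected and overtwisted, and Legendrian surgery on $\Lambda_0$
turns it into $bX^+$. We have
\[
H_{n-1}(Y';\bbZ)=H_{n-1}(Y;\bbZ)\oplus\bbZ e_Q\oplus\bbZ e_R,\qquad
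e_Q=[\Lambda_0].
\]

\emph{Step 2: a contact transformation of $Y'$.} Form $R\#R$ by summing two
copies of $R$ to $S^{2n-1}$ at antipodal Darboux balls. The antipodal map
extends to a contact involution $\sigma$ that exchanges the summands. Since
$\delta$ is a homomorphism, $\delta(\sigma)=0$.

As an almost contact manifold, $Y'=Y\#(R\#R)$. Isotope $\psi$ and $\sigma$ so
that each fixes a ball. By Lemma~\ref{lem:sum} and
Proposition~\ref{prp:formal}, the map $\psi\#\sigma$ is isotopic to a contact
transformation $\kappa$ of $Y'$ with
\begin{equation}\label{eq:kappa}
\delta(\kappa)=\delta(\psi),\qquad
\kappa_*e_Q=\pm e_R,\qquad \kappa_*e_R=\pm e_Q .
\end{equation}
Two spheres of dimension $n-1$ in $Y'$ are generically disjoint. After a small
contact isotopy of $\kappa$, the sphere $\Lambda_1=\kappa(\Lambda_0)$ is
therefore disjoint from $\Lambda_0$.

\emph{Step 3: two fillings.} Let $K$ be the Weinstein cobordism obtained by
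attaching handles to $Y'$ along both $\Lambda_0$ and $\Lambda_1$, and let $Y''$
be its upper boundary. Let $K_j$ be the cobordism given by the handle along
$\Lambda_j$ alone. The handles can be attached in either order, so
\[
K=K_0\cup K_0^{\mathrm c}=K_1\cup K_1^{\mathrm c},
\]
where $K_j^{\mathrm c}$ consists of the remaining handle. The upper boundary of
$K_0$ is $bX^+$. The map $\kappa$ induces an isomorphism $K_0\cong K_1$, and so
it identifies the upper boundary of $K_1$ with $bX^+$ as well. Hence
\begin{equation}
X_j=X^+\cup K_j^{\mathrm c},\qquad j=0,1,
\end{equation}
are Weinstein domains with the same contact boundary $Y''$.

The domain $X_0$ is obtained from $X^+$ by attaching a handle along
$\kappa(\Lambda_0)$, and $X_1$ by attaching one along $\kappa^{-1}(\Lambda_0)$.
By~\eqref{eq:kappa}, each of these spheres has the class $\pm e_R$ in
$H_{n-1}(Y\#R;\bbZ)$. In both cases the new handle thus cancels the
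$(n-1)$-handle of $X^+$ in homology. Since $n\geq3$, the cobordism from $Y$ to
$Y''$ formed by these two handles is simply connected, as are its ends. It is
therefore an $h$-cobordism, and hence a product.

It follows that $X_j$ is $X$ with a collar attached. So $X_j$ is diffeomorphic
to $X$, and its almost complex structure is homotopic to the given one. By (i)
we may take $X_0,X_1$ to be Stein domains. Let $\phi$ be the contact
transformation obtained by identifying both boundaries with $Y''$.

\emph{Step 4: the index.} The boundary terms in~\eqref{eq:AW} vanish, so
\[
\Rind(\cS_0,\phi_*\cS_1)=\langle X_0,X_1\rangle .
\]
Define fillings of $Y'$ by $A_j=X^+\cup\overline{K_j}$. By construction
$A_1=A_0^\kappa$. Using both identities of Lemma~\ref{lem:rules}(b), we find
\[
\langle A_j\cup K,X_j\rangle=\langle A_j\cup K_j,X^+\rangle
=\langle A_j,A_j\rangle=0 .
\]
Therefore, by the same lemma,
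\[
\langle X_0,X_1\rangle=\langle A_0\cup K,A_1\cup K\rangle
=\langle A_0,A_0^\kappa\rangle=\delta(\kappa)=\delta(\psi).\qedhere
\]
\end{proof}

\begin{remark}
We do not assert that $J_0$ and $J_1$ are homotopic through Stein structures.
This is why the proposition does not produce a self-map of a fillable contact
manifold.
\end{remark}

\section{Special Cases}\label{s:cases}

It remains to test condition~\eqref{eq:crit}. Let $t_j,\ell_j,e_j$ be the
coefficients $f_j$ for $\Td$, $L$ and $c$. They are the Taylor coefficients of
\[
\log\frac z{1-e^{-z}},\qquad \log\frac z{\tanh z},\qquad \log(1+z).
\]
Thus $t_1=\frac12$ and $e_j=(-1)^{j-1}/j$. The numbers $\ell_j$ vanish for odd
$j$, and the $t_j$ vanish for odd $j\geq3$. In terms of Bernoulli numbers,
$t_{2i}=-B_{2i}/(2i\,(2i)!)\neq0$, and
\begin{equation}\label{eq:ratios}
\frac{\ell_{2i}}{t_{2i}}=-4^i(4^i-2),\qquad
\frac{e_{2i}}{t_{2i}}=\frac{(2i)!}{B_{2i}}
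=(-1)^{i-1}\frac{(2\pi)^{2i}}{2\zeta(2i)} .
\end{equation}

\subsection{Manifolds of dimension $4k+1$}\label{ss:odd}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Here $n=2k+1\geq3$. If $c_1(H)$ is torsion, then $c_\phi=0$. The class $\hat A$
has no component in degree $4k+2$, and so $\cdeg(\phi)=\delta(\phi)=0$.

Suppose that $c_1(H)$ is not torsion. In each term $\ell_jL_{n-j}$ one of the
two indices is odd, so $L'(H)=0$. The component of $c'(H)$ in degree zero is
$e_n\neq0$. The components of $\Td'(H)$ in degrees zero and two are
\[
t_n=0\qquad\text{and}\qquad \tfrac12t_{n-1}c_1(H)\neq0 .
\]
Hence $\Td'(H)$ is not a multiple of $c'(H)$. So~\eqref{eq:crit} holds, and
Theorem~\ref{thm:crit} applies.
\end{proof}

\subsection{Thickenings of $S^2$ and $\CP^2$}

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
For $n=3$, give $X=S^2\times D^4$ an almost complex structure with $c_1=4x$.
This is possible by the exact sequence in the proof of Lemma~\ref{lem:five}. By
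(i), $X$ has a Weinstein structure in this class. Its boundary has the almost
contact structure of that lemma. Now apply Proposition~\ref{prp:stein} to the
powers of $g$.

For $n\geq4$, give $X=\CP^2\times D^{2n-4}$ the product complex structure. Its
handles have index at most $4$, so (i) applies again. The boundary is
$Y=\CP^2\times S^{2n-5}$, and $H$ is stably the pullback of $T\CP^2$. By
Propositions~\ref{prp:surgery} and~\ref{prp:stein}, it suffices to
check~\eqref{eq:crit}. For odd $n$ this was done in Section~\ref{ss:odd}.

Let $n$ be even, and suppose that $\Td'=\alpha L'+\beta c'$. In degree two
$\Td'$ and $L'$ vanish, while $c'$ equals $e_{n-1}c_1(H)\neq0$. So $\beta=0$.
The Todd genus and the signature of $\CP^2$ are both one. Hence the components
in degrees zero and four give $t_n=\alpha\ell_n$ and
$t_{n-2}=\alpha\ell_{n-2}$. This contradicts~\eqref{eq:ratios}.
\end{proof}

\subsection{Co-ball bundles}

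\begin{proof}[Proof of Theorem~\ref{thm:coball}]
Write $n=2m$ with $m\geq4$. Let $W$ be a closed, $3$-connected, almost
parallelizable $8$-manifold of non-zero signature, see~\cite{KM}. Then
$p_1(W)=0$ and $p_2(W)\neq0$ rationally, and $\chi(W)$ is positive and even.
Put
\[
M=(\CP^2\times S^{n-4})\,\#\,(W\times S^{n-8})\,\#\,r\,(S^3\times S^{n-3}).
\]
For $n=8$ the second summand is to be read as $W$. Each copy of
$S^3\times S^{n-3}$ lowers the Euler characteristic by two, and we choose $r$
so that $\chi(M)=0$. The manifold $M$ is simply connected, and rationally
\[
p_1(M)\neq0,\qquad p_1(M)^2=0,\qquad p_2(M)\neq0 .
\]

Let $\pi:Y=S^*M\to M$ be the projection. As $\chi(M)=0$, the map $\pi^*$ is
injective on rational cohomology. The standard contact structure satisfies
$H\oplus\bbC\cong\pi^*TM\otimes\bbC$. So $P_j(H)=0$ for odd $j$, and the
classes
\[
y_1=P_2(H)=2\pi^*p_1,\qquad y_2=P_4(H)=-4\pi^*p_2
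\]
are non-zero, with $y_1^2=0$. The components of $F'(H)$ in degrees $0$, $4$ and
$8$ are then
\[
f_n,\qquad f_{n-2}f_2\,y_1,\qquad f_{n-4}f_4\,y_2 .
\]

Form the $3\times3$ matrix of these coefficients, with rows for $\Td$, $L$ and
$c$. Divide each column by its first entry, and then each row by its first
entry. By~\eqref{eq:ratios} the result is
\[
\begin{pmatrix}1&1&1\\1&-u_1&-u_2\\1&-v_1&-v_2\end{pmatrix},
\]
where
\begin{align*}
u_1&=\frac{2(4^{m-1}-2)}{4^m-2}, &
u_2&=\frac{14(4^{m-2}-2)}{4^m-2},\\
v_1&=\frac{\zeta(2m)}{2\zeta(2m-2)\zeta(2)}, &
v_2&=\frac{\zeta(2m)}{2\zeta(2m-4)\zeta(4)} .
\end{align*}
For $m\geq4$ these numbers are positive, and
\[
u_1<\tfrac12,\qquad v_2<\tfrac12,\qquad u_2>\tfrac34,\qquad
v_1>\frac1{2\zeta(6)\zeta(2)}>0.29 .
\]
The determinant therefore satisfies
\[
(1+u_1)(1+v_2)-(1+u_2)(1+v_1)<2.25-1.75\cdot1.29<0 .
\]
Thus $\Td'$, $L'$ and $c'$ are linearly independent, and~\eqref{eq:crit} holds.

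The first assertion follows from Theorem~\ref{thm:crit}, applied to an
overtwisted structure homotopic to $H$. The second follows from
Propositions~\ref{prp:surgery} and~\ref{prp:stein}, applied to $X=B^*M$.
\end{proof}

\section{Appendix: Stable complex structures on mapping tori}

The next lemma is a relative form of a classical criterion of
Sutherland~\cite{Su}. We include the proof because we need the structure on a
fiber to remain fixed.

\begin{lemma}\label{lem:destab}
Let $(Y,H)$ be a closed, connected almost contact manifold of dimension $2n-1$,
and let $\psi$ be an orientation preserving diffeomorphism of $Y$. Suppose that
$Z=Z_\psi$ has a stable complex structure that restricts on a fiber $Y$ to the
one defined by $H$, and that $c_n[Z]=0$. Then $\psi^*H$ is homotopic to $H$ as
an almost contact structure.
\end{lemma}

\begin{proof}
Let $T^vZ$ be the tangent bundle along the fibers, and put
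$E=T^vZ\oplus\bbR\cong TZ$. Choose a metric on $E$. The structure $H$ gives an
orthogonal complex structure $J_H$ on $E$ over $Y$. It suffices to extend $J_H$
over $Z$. Indeed, after cutting $Z$ along $Y$, an extension is a path of almost
contact structures from $H$ to $\psi^*H$.

By hypothesis, for some $r\geq1$ there is an orthogonal complex structure $J$
on $E\oplus\bbC^r$ that equals $J_H\oplus i$ over $Y$. Let $\epsilon$ be the
last basis vector of $\bbC^r$. Both $J\epsilon$ and $i\epsilon$ are sections of
the unit sphere bundle of the real orthogonal complement $\epsilon^\perp$, and
they agree over $Y$. The fiber of this bundle is $S^{2n+2r-2}$.

The map $J\mapsto J\epsilon$ is a fibration. So a homotopy from $J\epsilon$ to
$i\epsilon$, relative to $Y$, lifts to a homotopy of $J$, relative to $Y$. It
ends at a structure that splits off the last copy of $\bbC$. If $r\geq2$, such
a homotopy exists for reasons of dimension. We may therefore assume that $r=1$.

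The fiber is now $S^{2n}$, and the only obstruction is the difference class
$d\in H^{2n}(Z,Y;\bbZ)\cong\bbZ$ of the two sections. Pull back the vertical
tangent bundle of the sphere bundle by each section. Since $\chi(S^{2n})=2$,
the Euler numbers of the two pullbacks differ by $\pm2d$. The pullback by
$J\epsilon$ is the $J$-complex orthogonal complement of $\epsilon$, with Euler
number $\pm c_n[Z]=0$. The pullback by $i\epsilon$ is $E$, which has a nowhere
vanishing section. Hence $d=0$, and $J_H$ extends.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BEM}
{\sc M.~S. Borman, Y.~Eliashberg, and E.~Murphy}, {\em Existence and
classification of overtwisted contact structures in all dimensions}, Acta
Math., 215 (2015), pp.~281--361.

\bibitem{BG}
{\sc L.~Boutet de Monvel and V.~Guillemin}, {\em The spectral theory of
Toeplitz operators}, Ann. of Math. Studies 99, Princeton University Press,
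1981.

\bibitem{CMP}
{\sc R.~Casals, E.~Murphy, and F.~Presas}, {\em Geometric criteria for
overtwistedness}, J. Amer. Math. Soc., 32 (2019), pp.~563--604.

\bibitem{CE}
{\sc K.~Cieliebak and Y.~Eliashberg}, {\em From Stein to Weinstein and back},
Colloquium Publications 59, Amer. Math. Soc., 2012.

\bibitem{Ep}
{\sc C.~L. Epstein}, {\em Subelliptic Spin${}_{\bbC}$ Dirac operators, III. The
Atiyah-Weinstein conjecture}, Ann. of Math., 168 (2008), pp.~299--365;
arXiv:math/0507547.

\bibitem{EM}
{\sc C.~L. Epstein and R.~Melrose}, {\em Contact degree and the index of
Fourier integral operators}, Math. Res. Lett., 5 (1998), pp.~363--381.

\bibitem{Fam}
{\em A family index theorem for contact degree}, preprint, arXiv:2612.15767,
2026.

\bibitem{HSS}
{\sc B.~Hanke, T.~Schick, and W.~Steimle}, {\em The space of metrics of
positive scalar curvature}, Publ. Math. IH\'ES, 120 (2014), pp.~335--367.

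\bibitem{KM}
{\sc M.~Kervaire and J.~Milnor}, {\em Groups of homotopy spheres, I}, Ann. of
Math., 77 (1963), pp.~504--537.

\bibitem{KKR}
{\sc M.~Krannich, A.~Kupers, and O.~Randal-Williams}, {\em An
$\mathbb{HP}^2$-bundle over $S^4$ with nontrivial $\hat A$-genus}, C. R. Math.,
359 (2021), pp.~149--154.

\bibitem{La}
{\sc O.~Lazarev}, {\em Maximal contact and symplectic structures}, J. Topol.,
13 (2020), pp.~1058--1083.

\bibitem{LNT}
{\sc E.~Leichtnam, R.~Nest, and B.~Tsygan}, {\em Local formula for the index of
a Fourier integral operator}, J. Differential Geom., 59 (2001), pp.~269--300.

\bibitem{MM}
{\sc V.~Mathai and R.~Melrose}, {\em Geometry of pseudodifferential algebra
bundles and Fourier integral operators}, Duke Math. J., 166 (2017),
pp.~1859--1922.

\bibitem{Mi}
{\sc J.~Milnor}, {\em On the cobordism ring $\Omega^*$ and a complex analogue,
I}, Amer. J. Math., 82 (1960), pp.~505--521.

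\bibitem{Mu}
{\sc E.~Murphy}, {\em Loose Legendrian embeddings in high dimensional contact
manifolds}, arXiv:1201.2245.

\bibitem{Su}
{\sc W.~A. Sutherland}, {\em A note on almost complex and weakly complex
structures}, J. London Math. Soc., 40 (1965), pp.~705--712.

\bibitem{Wa}
{\sc C.~T.~C. Wall}, {\em Surgery on compact manifolds}, 2nd ed., Amer. Math.
Soc., 1999.

\bibitem{We}
{\sc A.~Weinstein}, {\em Some questions about the index of quantized contact
transformations}, RIMS K\^oky\^uroku, 1014 (1997), pp.~1--14.

\bibitem{Ze}
{\sc S.~Zelditch}, {\em Index and dynamics of quantized contact
transformations}, Ann. Inst. Fourier, 47 (1997), pp.~305--363.

\end{thebibliography}
\end{document}
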